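\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption $\mathcal A$}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}

\title{On the dispersion-dominated limit of the modified KdV--Burgers equation and of its hyperbolic approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the singular limit of $u_t+(u^3)_x=\eps u_{xx}+\gamma u_{xxx}$ in the whole range $\eps^2\ll\gamma\ll\eps$, for arbitrary periodic initial data in $L^4$. Strong compactness was previously known only for $\gamma=O(\eps^2)$, and only along subsequences. We prove that the entire family converges strongly, uniformly in time, to a nonclassical solution of the cubic conservation law which is given by an explicit formula. Its modulus is the entropy solution with datum $|u_0|$, and its sign is transported with velocity $u^2$. Thus every sign change travels as an undercompressive shock with kinetic relation $u_+=-u_-$. The condition $\gamma=o(\eps)$ is sharp: if $\eps=O(\gamma)$, no subsequence converges strongly once the limit dissipates entropy.\\
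The proof rests on a one-parameter family of dissipated entropies and on an exact exponential conservation law. It tolerates residuals of polynomial size. As a consequence, the hyperbolic-parabolic approximation of Barthwal, Dhaouadi and Rohde has the same nonclassical limit when its relaxation parameter grows like a fixed power of $1/\eps$.
\end{abstract}

\medskip
\noindent\textbf{Mathematics subject classification.} 35L65, 35L67, 35B25, 35Q53, 35A35.

\section{Introduction}
We study on $I=(0,1)$, with periodic boundary conditions, the modified Korteweg--de Vries--Burgers equation
\begin{equation}\label{main}
u_t+(u^3)_x=\eps u_{xx}+\gamma u_{xxx}\quad\text{in } I_T:=I\times(0,T),
\end{equation}
where $\eps\ge0$ and $\gamma>0$. As both parameters vanish, it formally reduces to
\begin{equation}\label{cl}
u_t+(u^3)_x=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
Equation \eqref{main} is the standard model for the selection of undercompressive shock waves by viscosity and capillarity \cite{JMS,HL,EHS}. The basic questions are whether its solutions converge, and which of the many weak solutions of \eqref{cl} they select.

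The known answers depend on the ratio $\gamma/\eps^2$. Schonbek \cite{Sch} proved by compensated compactness that a subsequence converges to a weak solution if $\gamma=O(\eps^2)$. If $\gamma=o(\eps^2)$, the limit is the Kruzhkov solution; see \cite{Sch,HL}, and \cite{KL} for Lipschitz fluxes. Jacobs, McKinney and Shearer \cite{JMS} classified the traveling waves of \eqref{main}. The undercompressive ones with $u_->0$ obey the kinetic relation
\begin{equation}\label{kinetic}
u_+=-u_-+\theta,\qquad \theta:=\frac{\sqrt2\,\eps}{3\sqrt\gamma}.
\end{equation}
For $\gamma\gg\eps^2$ the compactness argument breaks down, since its bound on the entropy production is of order $\sqrt\gamma/\eps$. This regime is often described as one in which only weak limits of Lax--Levermore type \cite{LL} exist; see \cite[Section 1]{KL} and \cite[Section 3.2]{LeF}. On the other hand, Perthame and Ryzhik \cite{PR} showed for convex fluxes that \emph{traveling waves} converge strongly whenever $\gamma=o(\eps)$. Their profiles oscillate more and more, but only in a layer of width about $\gamma/\eps$.

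A related question concerns lower-order approximations of \eqref{main}. Corli and Rohde \cite{CR} studied the diffusion-dispersion limit for an elliptic relaxation. Barthwal, Dhaouadi and Rohde \cite{BDR} introduced a hyperbolic-parabolic relaxation, see \eqref{bdr} below, and proved its convergence for fixed $\eps,\gamma$ and monotone Lipschitz fluxes. Their computations capture undercompressive shocks, but their Gronwall constant depends exponentially on derivatives of the solution. They leave the diffusion-dispersion limit of the system open.

\medskip
In this article we solve the limit problem for \eqref{main} in the range $\eps^2\ll\gamma\ll\eps$. No smallness, bounded variation or restriction on the sign changes of $u_0$ is needed. The limit is
\begin{equation}\label{formula}
\bar u=\partial_x\,G(H),\qquad H(x,t)=\min_{y\le x}\Big\{\int_0^y|u_0|\,dx'+\frac{2(x-y)^{3/2}}{\sqrt{27\,t}}\Big\},
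\end{equation}
where $G$ is determined by $G(\int_0^x|u_0|)=\int_0^xu_0$.\\
In Section \ref{sec:structure} we characterize $\bar u$ and derive two exact identities for \eqref{main}. The first one gives dissipated versions of the entropies $\sqrt{u^2+\kappa^2}$. It will make $|u|$ compact and show that the $L^1$-norm cannot increase. The second one is a conservation law for an exponential of the primitive of $u$. It will show that the $L^1$-norm of the weak limit cannot decrease. Together they exclude oscillations of the sign.\\
Section \ref{sec:asymptotics} contains the main results: convergence for \eqref{main} (Theorem \ref{thm1}), sharpness of $\gamma=o(\eps)$ (Theorem \ref{thm2}) and convergence for the system of \cite{BDR} (Theorem \ref{thm3}). Section \ref{sec:examples} gives two examples, and Section \ref{sec:conclusions} lists what remains open.

\medskip
Several ingredients have precedents. The substitution \eqref{riccati} is the classical link between the mKdV equation and the exponential Calogero--Degasperis equation \cite{CD}. Generating conservation laws by such substitutions goes back to Miura, Gardner and Kruskal \cite{MGK}, and Killip and Vi\c{s}an \cite{KV} made one-parameter families of local conservation laws a tool for a priori estimates. For $\eps=0$, the density in Lemma \ref{lem:exp} is the squared eigenfunction associated with the Miura transformation. What we add is the behavior of these quantities under viscosity. That one entropy suffices for a convex flux is due to Panov \cite{Pan} and De~Lellis, Otto and Westdickenberg \cite{DOW}, see also \cite{CC}; our proof of the version needed here adapts the test function of \cite{DOW}. The splitting into a modulus and a transported direction is familiar from the Keyfitz--Kranzer system, see \cite{Fre,ACFS}. Finally, recent results for KdV--Burgers shocks \cite{CEKS} and for composite waves of \eqref{main} with $\gamma<0$ \cite{EHK} concern perturbations of a given wave pattern, with $|\gamma|/\eps^2$ bounded.

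\subsection*{Notations}
Functions on $I$ are extended periodically to $\R$, and $\|\cdot\|_m$ is the norm of $L^m(I)$. We write $a_\pm=\max(\pm a,0)$. Limits are taken along an arbitrary sequence of parameters $(\eps,\gamma)\to(0,0)$, and the members of a corresponding sequence of functions are denoted by $u^\gamma$. Constants $C$ do not depend on the member of the sequence. We set
\[
\sigma=\sqrt{\gamma/2},\qquad\text{so that}\qquad \gamma=2\sigma^2,\quad \eps=3\sigma\theta .
\]
For $\kappa\ge0$ we use the entropy/entropy-flux pairs
\[
\eta_\kappa(u)=\sqrt{u^2+\kappa^2},\qquad q_\kappa=\eta_\kappa^3-3\kappa^2\eta_\kappa,\qquad q_\kappa'(u)=3u^2\eta_\kappa'(u).
\]
Throughout, $T>0$ and $u_0\in L^4(I)\setminus\{0\}$ are fixed.

\section{The limit solution and the structure of the equation}\label{sec:structure}

\subsection{A nonclassical solution of the cubic conservation law}
Let $h_0(x)=\int_0^xu_0$ and $H_0(x)=\int_0^x|u_0|$. The function $H_0$ maps $\R$ onto $\R$, and $|h_0(x)-h_0(y)|\le|H_0(x)-H_0(y)|$. Hence there is a unique $1$-Lipschitz function $G$ with $h_0=G\circ H_0$. Since $h_0$ and $H_0$ have the same variation on every interval, $|G'|=1$ a.e.

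\begin{definition}
Let $H$ be given by \eqref{formula} for $t>0$, and let $H(\cdot,0)=H_0$. We set $\bar r=H_x$ and $\bar u=G(H)_x$.
\end{definition}

As $H_0$ is nondecreasing, $H$ is the Hopf--Lax solution of $H_t+|H_x|^3=0$. So $\bar r\ge0$ is the entropy solution of the cubic conservation law with datum $|u_0|$. We recall the standard consequences of this formula, see \cite[Chapter 11]{Daf}. The function $H$ is continuous, and for $t>0$ one has $3t\,\bar r^2=x-y(x,t)$ with a minimizer $y(x,t)$ that is nondecreasing in $x$. By periodicity the variation over one period satisfies
\begin{equation}\label{tv}
\operatorname{TV}\big(\bar r(\cdot,t)^2\big)\le \frac{2}{3t}.
\end{equation}
Together with the continuity of $H$, this gives $\bar r\in C((0,T];L^2(I))$. The chain rule yields $|\bar u(\cdot,t)|=\bar r(\cdot,t)$ a.e.\ for every $t$. If $u_0$ has one sign, then $\bar u=\pm\bar r$ is the classical entropy solution.

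\begin{proposition}[Characterization of the limit]\label{prop:char}
Let $0\le r\in L^\infty(0,T;L^4(I))$ be a weak solution of $r_t+(r^3)_x=0$ with datum $|u_0|$, such that $\eta_1(r)_t+q_1(r)_x\le0$ in $\R\times(0,T)$.
\begin{enumerate}
\item[(i)] Then $r=\bar r$.
\item[(ii)] If $u$ is a weak solution of \eqref{cl} with $|u|=r$, then $u=\bar u$.
\end{enumerate}
\end{proposition}

\begin{proof}
All densities below lie in $L^4_{\rm loc}$ and all fluxes in $L^{4/3}_{\rm loc}$. By mollification we may therefore use continuous test functions $\varphi$ with $\varphi_x\in L^4$ and $\varphi_t\in L^{4/3}$.

(i) Let $\tilde H=H_0-\int_0^tr^3\,dt'$. Then $\tilde H_x=r$ and $\tilde H_t=-r^3$. This function is uniformly H\"older continuous in $x$ and Lipschitz in $t$ with values in $L^{4/3}_{\rm loc}$. Hence it is continuous on $\R\times[0,T]$, and it grows linearly in $x$. For $a\ge0$ we have $\tilde H_t+a\tilde H_x=ar-r^3\le2(a/3)^{3/2}$. Integration along lines gives $\tilde H\le H$.

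For the converse, fix $x_0\in\R$, $t_0\in(0,T]$ and $\tau\in(0,1]$. Put $g(v)=v_+^3$ and
\[
Z(x,t)=\max_{v\in\R}\Big\{v(x_0-x)-(t_0-t)g(v)-\frac\tau2v^2\Big\},\qquad 0\le t\le t_0 .
\]
The maximizer $v=v(x,t)$ solves $x_0-x=(t_0-t)g'(v)+\tau v$. It is of class $C^1$, and
\[
Z_x=-v,\qquad Z_t=g(v),\qquad v_t+g(v)_x=0,\qquad |v_x|\le1/\tau .
\]
Moreover $Z(x_0,t_0)=0$, and $Z$ grows superlinearly in $x$, uniformly in $t$ and $\tau$. Choose $m_0<\min(H_0+Z(\cdot,0))$ and set $K=\tilde H+Z-m_0$. The set $\{K<0\}$ is bounded and stays away from $t=0$. We claim that it is empty.

Let $\eta=\eta_1$, and define $q$ by $q'=g'\eta'$ and $q=q_1$ on $[0,\infty)$. Introduce the relative quantities
\begin{gather*}
\eta(r|v)=\eta(r)-\eta(v)-\eta'(v)(r-v),\qquad g(r|v)=g(r)-g(v)-g'(v)(r-v),\\
q(r|v)=q(r)-q(v)-\eta'(v)\big(g(r)-g(v)\big).
\end{gather*}
Since $0<\eta''\le1$, the equations for $r$ and $v$ give the relative entropy inequality
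\begin{equation}\label{relent}
\eta(r|v)_t+q(r|v)_x\le-\eta''(v)\,v_x\,g(r|v)\le\tau^{-1}g(r|v).
\end{equation}
From $K_x=r-v$ and $K_t=g(v)-g(r)$ we compute
\[
D:=K_t\,\eta(r|v)+K_x\,q(r|v)=\frac12\int_v^r\!\!\int_v^r\big(g'(a)-g'(b)\big)\big(\eta'(a)-\eta'(b)\big)\,da\,db ,
\]
and the integrand is nonnegative. Let $|v|\le A$ on $\{K<0\}$. For large $r$, restricting the integral to $a\in[r/2,r]$ and $b\in[A,A+1]$ shows that $r^3\le CD$. For bounded $r$ we have $g(r|v)\le C\eta(r|v)$. Hence there is $\lambda>0$ with
\[
\tau^{-1}g(r|v)\le\lambda\big(\eta(r|v)+D\big)\quad\text{on }\{K<0\}.
\]
The function $\Phi(K)=e^{-\lambda K}K_-^2$ satisfies $\Phi'\le-\lambda\Phi$. Testing \eqref{relent} with $\Phi(K)$ yields, in the sense of distributions,
\[
\frac{d}{dt}\int_\R\Phi(K)\eta(r|v)\,dx\le\int_\R\Phi'(K)D+\lambda\Phi(K)\big(\eta(r|v)+D\big)\,dx\le\lambda\int_\R\Phi(K)\eta(r|v)\,dx .
\]
The integral on the left vanishes for small $t$, hence for almost all $t$. Thus $K_x=r-v=0$ a.e.\ on $\{K<0\}$. So $K_-$ does not depend on $x$. As its support is bounded, the claim follows.

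Evaluating $K\ge0$ at $(x_0,t_0)$, we obtain $\tilde H(x_0,t_0)\ge\min_y(H_0(y)+Z(y,0))$. As $\tau\downarrow0$, the function $Z(y,0)$ increases to $2(x_0-y)^{3/2}/\sqrt{27t_0}$ for $y\le x_0$, and to $+\infty$ for $y>x_0$. The minima of an increasing family of continuous coercive functions converge to the minimum of its limit. Therefore $\tilde H(x_0,t_0)\ge H(x_0,t_0)$.

(ii) Let $h=h_0-\int_0^tu^3\,dt'$, so that $h_x=u$. Both $h$ and $H$ are annihilated a.e.\ by $\partial_t+r^2\partial_x$. By the chain rule, so is $d=h-G(H)$. The function $d$ is continuous and vanishes at $t=0$. It is periodic in $x$, because $G(y+\|u_0\|_1)=G(y)+\int_Iu_0$. Testing the equation for $r$ with $d^2$ shows that $\int_Ir\,d^2\,dx$ is constant in time, and hence zero. So at almost every point $d=0$ or $r=0$. The gradient of $d$ vanishes a.e.\ on both sets. Therefore $d\equiv0$ and $u=\bar u$.
\end{proof}

\subsection{Qualitative properties of the diffusive-dispersive equation}
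To cover the relaxation system as well, we allow for a periodic residual $R$ and consider
\begin{equation}\label{forced}
u_t+(u^3)_x=\eps u_{xx}+\gamma u_{xxx}+R_x .
\end{equation}
We call a periodic solution \emph{regular} if $u\in W^{1,\infty}(0,T;C^k)$ and $R\in L^\infty(0,T;C^k)$ for all $k$.

\subsubsection{A one-parameter family of dissipated entropies}
Fix $\kappa>0$. To a smooth periodic function $u$ we associate $z$, $s$ and $c$ through
\begin{equation}\label{riccati}
u=s+\sigma z_x,\qquad s=\kappa\sinh z,\qquad c=\kappa\cosh z=\eta_\kappa(s).
\end{equation}
The linearization of this relation is $\cL=c+\sigma\partial_x$. On periodic functions it has the positivity preserving inverse
\[
\cL^{-1}g(x)=\frac1\sigma\int_{-\infty}^x\exp\Big(-\frac1\sigma\int_y^xc\Big)g(y)\,dy,\qquad\text{and}\qquad\int_Ic\,\cL^{-1}g\,dx=\int_Ig\,dx .
\]

\begin{lemma}[Properties of the substitution]\label{lem:riccati}
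Equation \eqref{riccati} has a unique periodic solution $z$. It is smooth and depends smoothly on $u$. For every smooth periodic $\tilde u$ we have
\begin{gather}
\|s\|_4\le\|u\|_4,\qquad \int_Ic\,z_x^2\,dx\le\kappa^{-1}\|u_x\|_2^2,\label{ric1}\\
\|u-s\|_1\le2\|u-\tilde u\|_1+\sigma\kappa^{-1}\|\tilde u_x\|_2 .\label{ric2}
\end{gather}
\end{lemma}

\begin{proof}
The period map of $\sigma z_x=u-\kappa\sinh z$ maps the interval $\{|\kappa\sinh z|\le\|u\|_\infty\}$ into itself, so it has a fixed point. Let $\tilde z,\tilde s$ correspond to $\tilde u$. Multiplying the difference of the two equations by $\operatorname{sgn}(z-\tilde z)$ gives $\|s-\tilde s\|_1\le\|u-\tilde u\|_1$. This proves uniqueness. Smooth dependence follows from the implicit function theorem.

Multiplying \eqref{riccati} by $s^3$ gives $\int s^4=\int us^3$. Multiplying $u_x=\cL z_x$ by $z_x$ gives $\int cz_x^2=\int u_xz_x$. Since $c\ge\kappa$, H\"older's inequality yields \eqref{ric1}. In particular $\|\tilde u-\tilde s\|_2=\sigma\|\tilde z_x\|_2\le\sigma\kappa^{-1}\|\tilde u_x\|_2$, and \eqref{ric2} follows.
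\end{proof}

The entropy $\eta_\kappa$, evaluated at $s$ instead of $u$, has no dispersive production. Its viscous production has a sign.

\begin{lemma}[Entropy balance]\label{lem:entropy}
Let $u$ be a regular solution of \eqref{forced}. Put $Y_1=\cL^{-1}(sz_x^2)$ and $Y_2=\cL^{-1}(cz_x^2)$. Then
\begin{equation}\label{balance}
\eta_\kappa(s)_t+q_\kappa(s)_x=B_x-\mu+S,
\end{equation}
where
\[
B=\gamma sz_{xx}-\frac\gamma2cz_x^2+\eps sz_x-\eps\sigma Y_2,\qquad \mu=\eps(cY_2-sY_1),\qquad S=s\,\cL^{-1}R_x .
\]
Moreover $\mu\ge0$, and at almost every time
\begin{equation}\label{bounds}
\|\mu\|_1\le2\eps\int_Icz_x^2\,dx,\qquad \kappa\|Y_2\|_1\le\int_Icz_x^2\,dx,\qquad\|S\|_1\le\frac2\sigma\|cR\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{riccati}, we find
\[
u_t=\cL z_t,\quad u_x=\cL z_x,\quad u_{xx}=\cL z_{xx}+sz_x^2,\quad u_{xxx}=\cL z_{xxx}+3sz_xz_{xx}+cz_x^3 .
\]
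We also have $\cL(z_x^3)=cz_x^3+3\sigma z_x^2z_{xx}$ and $\cL(s^2z_x)=s^2u_x+2\sigma scz_x^2$. Thus
\[
u^2u_x=s^2u_x+(2\sigma sz_x+\sigma^2z_x^2)(cz_x+\sigma z_{xx})=\cL(s^2z_x)+2\sigma^2sz_xz_{xx}+\sigma^2cz_x^3+\sigma^3z_x^2z_{xx}.
\]
Since $\gamma=2\sigma^2$, these identities combine to
\[
\gamma u_{xxx}-3u^2u_x=\cL\Big(\gamma z_{xxx}-\frac\gamma2z_x^3-3s^2z_x\Big).
\]
Therefore \eqref{forced} is equivalent to
\[
z_t+3s^2z_x=\gamma\Big(z_{xxx}-\frac12z_x^3\Big)+\eps(z_{xx}+Y_1)+\cL^{-1}R_x .
\]
We multiply by $s$. The left side becomes $c_t+(c^3-3\kappa^2c)_x$. On the right side we use
\[
s\Big(z_{xxx}-\frac12z_x^3\Big)=\Big(sz_{xx}-\frac12cz_x^2\Big)_x,\qquad sz_{xx}=(sz_x)_x-cz_x^2=(sz_x-\sigma Y_2)_x-cY_2 .
\]
This proves \eqref{balance}. From $|s|\le c$ and the positivity of $\cL^{-1}$ we get $|Y_1|\le Y_2$, and so $0\le\mu\le2\eps cY_2$. The first two bounds follow from $\int cY_2=\int cz_x^2$. The third one follows from $\sigma\cL^{-1}R_x=R-\cL^{-1}(cR)$.
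\end{proof}

\subsubsection{An exponential conservation law}
The \emph{potential} of a regular solution of \eqref{forced} is the function $h$ on $\R\times[0,T]$ with
\begin{equation}\label{potential}
h_x=u,\qquad h_t=-u^3+\eps u_x+\gamma u_{xx}+R,\qquad h(0,0)=0 .
\end{equation}

\begin{lemma}[Exponential conservation law]\label{lem:exp}
Let $\theta$ be as in \eqref{kinetic}, and set
\[
\Pi=\exp\Big(\frac{h+\theta x-\theta^3t}{\sigma}\Big),\qquad W=u^2-\theta u+\theta^2-2\sigma u_x .
\]
Then $\Pi_t+(W\Pi)_x=\sigma^{-1}R\,\Pi$.
\end{lemma}

\begin{proof}
We have $\sigma\Pi_t=(h_t-\theta^3)\Pi$ and $\sigma(W\Pi)_x=((u+\theta)W+\sigma W_x)\Pi$. Furthermore
\[
(u+\theta)W+\sigma W_x=u^3+\theta^3-3\sigma\theta u_x-2\sigma^2u_{xx}=u^3+\theta^3-\eps u_x-\gamma u_{xx}.
\]
Now add the two expressions and use \eqref{potential}.
\end{proof}

\section{Diffusive-dispersive asymptotics}\label{sec:asymptotics}
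We first prove convergence for approximate solutions. We then apply the result to \eqref{main} and to its relaxation.

\subsection{Asymptotics for solutions with a small residual}

\begin{assumption}
We have $\eps>0$ and $\gamma=o(\eps)$. The functions $u^\gamma$ are regular solutions of \eqref{forced} with residuals $R^\gamma$. They are bounded in $L^\infty(0,T;L^4(I))$, and
\[
\|u^\gamma(\cdot,0)-u_0\|_2\to0,\qquad\|R^\gamma\|_{L^2(I_T)}=o(\sqrt\gamma),\qquad\|R^\gamma\|_{L^1(0,T;L^\infty(I))}\to0 .
\]
\end{assumption}

Multiplying \eqref{forced} by $u^\gamma$ and using Young's inequality, we obtain for $t'\le t$
\begin{equation}\label{l2}
\|u^\gamma(t)\|_2^2+\eps\int_{t'}^t\|u^\gamma_x\|_2^2\le\|u^\gamma(t')\|_2^2+\eps^{-1}\|R^\gamma\|_{L^2(I_T)}^2=\|u^\gamma(t')\|_2^2+o(1).
\end{equation}
Let $h^\gamma$ be the potential of $u^\gamma$. Then $h^\gamma_x$ is bounded in $L^\infty(0,T;L^4)$ and $h^\gamma_t$ is bounded in $L^2(0,T;H^{-2})$. By the Aubin--Lions--Simon lemma, along a subsequence,
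\begin{equation}\label{hconv}
h^\gamma\to h\quad\text{uniformly on compact subsets of }\R\times[0,T].
\end{equation}
We put $u=h_x\in L^\infty(0,T;L^4)$. Then $u^\gamma(t_\gamma)\rightharpoonup u(t)$ in $L^4(I)$ whenever $t_\gamma\to t$. Also $u(0)=u_0$, and $\int_Iu(t)\,dx=\int_Iu_0\,dx$ for all $t$.

\begin{lemma}[Compactness of the modulus]\label{lem:modulus}
Let Assumption $\mathcal A$ hold. Along a further subsequence, $|u^\gamma|$ converges in $L^m(I_T)$ for all $m<4$. The limit $r$ lies in $L^\infty(0,T;L^4)$ and satisfies
\begin{equation}\label{entineq}
\int_0^T\!\!\int_I\eta_\kappa(r)\varphi_t+q_\kappa(r)\varphi_x\,dx\,dt+\int_I\eta_\kappa(u_0)\varphi(\cdot,0)\,dx\ge0
\end{equation}
for all $\kappa\ge0$ and all smooth periodic $\varphi\ge0$ that vanish near $t=T$.
\end{lemma}

\begin{proof}
Fix $\kappa>0$ and let $z,s,c$ correspond to $u^\gamma$. By \eqref{ric1} and \eqref{l2}, the functions $s$ and $c$ are bounded in $L^\infty(0,T;L^4)$, and
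\[
\iint_{I_T}cz_x^2\le\frac C\eps,\qquad\|u^\gamma-s\|_{L^2(I_T)}+\sigma\|u^\gamma_x\|_{L^2(I_T)}\le C\sqrt{\gamma/\eps}.
\]
Since $\gamma sz_{xx}=2\sigma su^\gamma_x-2sc(u^\gamma-s)$, we deduce with \eqref{bounds} that
\[
\|B\|_{L^1(I_T)}\le C\big(\sqrt{\gamma/\eps}+\gamma/\eps+\sqrt\eps+\sigma\big)\to0,\qquad\|\mu\|_{L^1(I_T)}\le C,\qquad\|S\|_{L^1(I_T)}\to0 .
\]
The differences $\eta_\kappa(s)-\eta_\kappa(u^\gamma)$ and $q_\kappa(s)-q_\kappa(u^\gamma)$ also tend to zero in $L^1(I_T)$. Hence every finite linear combination $(\eta,q)$ of the pairs $(\eta_\kappa,q_\kappa)$, $\kappa>0$, satisfies
\begin{equation}\label{decomp}
\eta(u^\gamma)_t+q(u^\gamma)_x=\operatorname{div}_{t,x}A^\gamma+b^\gamma,\qquad\|A^\gamma\|_{L^1(I_T)}\to0,\quad\|b^\gamma\|_{L^1(I_T)}\le C .
\end{equation}

Suppose that $\eta$ and $q$ are bounded. We claim that \eqref{decomp} is then precompact in $H^{-1}_{\rm loc}$, which is a form of Murat's lemma. Multiply $(\eta,q)(u^\gamma)$ by a cutoff function in time and regard the product $F^\gamma$ as a vector field on a two-dimensional torus. Its divergence again has the form \eqref{decomp}. The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^4$ and of weak type $(1,1)$, while $\nabla\Delta^{-1}$ is compact on $L^1$. So $\nabla\Delta^{-1}\operatorname{div}F^\gamma$ is bounded in $L^4$ and precompact in measure. It is thus precompact in $L^2$, which proves the claim. The conclusion extends to uniform limits of such pairs $(\eta,q)$.

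Write $k=\kappa^2$. The derivatives of $(\eta_\kappa,q_\kappa)$ with respect to $k$ of orders two, three and four are bounded for $u\in\R$ and $k\in[1,2]$. So the second and third derivatives at $k=1$ are uniform limits of bounded difference quotients. With $y=(1+u^2)^{-1/2}$ they equal
\[
-\tfrac14\,(y^3,\;9y-3y^3)\qquad\text{and}\qquad\tfrac38\,(y^5,\;5y^3-3y^5).
\]
We apply the div-curl lemma \cite{Tar}: the determinant of two planar vector fields is weakly continuous along $L^2$-bounded sequences whose divergences are precompact in $H^{-1}_{\rm loc}$. For the Young measure $\nu$ of the sequence $y(u^\gamma)\in(0,1]$ it gives, at almost every point,
\[
\iint\Big[9(a-b)(a^5-b^5)-5(a^3-b^3)^2\Big]\,d\nu(a)\,d\nu(b)=0 .
\]
The integrand equals $45\big[\int_b^a1\,dy\int_b^ay^4\,dy-(\int_b^ay^2\,dy)^2\big]$. It is positive for $a\neq b$ by the Cauchy--Schwarz inequality. Thus $\nu$ is a Dirac mass, and a subsequence of $|u^\gamma|$ converges a.e. The $L^4$-bound gives the asserted convergence.

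By \eqref{ric2} we have $s(\cdot,0)\to u_0$ in $L^1(I)$. As $\eta_\kappa,q_\kappa$ are even and $\mu\ge0$, the limit of \eqref{balance} is \eqref{entineq}. The case $\kappa=0$ follows by letting $\kappa\to0$.
\end{proof}

Even entropies cannot detect oscillations between $r$ and $-r$. These are excluded by the next lemma, which is where we use that dispersion dominates.

\begin{lemma}[No loss of $L^1$-norm]\label{lem:l1}
Let Assumption $\mathcal A$ hold, and let $\eps^2=o(\gamma)$. Then $\|u(t)\|_1\ge\|u_0\|_1$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
\emph{Step 1: local maxima of $h$ persist.} Let $a<b$, $0\le t_1<t_2\le T$ and $M=\max_{[a,b]}h(\cdot,t_1)$. Suppose that $h(a,t)<M$ and $h(b,t)<M$ for all $t\in[t_1,t_2]$. We show that
\begin{equation}\label{persist}
\max_{[a,b]}h(\cdot,t_2)\ge M .
\end{equation}
Choose $d>0$ and $\chi\in C_0^\infty(a,b)$ with $0\le\chi\le1$, such that $h(x,t)\le M-2d$ whenever $x\in[a,b]$, $\chi(x)\ne1$ and $t\in[t_1,t_2]$. Let $\Pi,W$ correspond to $u^\gamma$, and put $N(t)=\int\chi\Pi\,dx$. Lemma \ref{lem:exp} gives
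\[
N'\ge-\sigma^{-1}\|R^\gamma\|_\infty N-\int|\chi'W|\,\Pi\,dx .
\]
Since $\theta\to0$, it follows from \eqref{hconv} that $\sigma\log\Pi\to h$ uniformly on $[a,b]\times[t_1,t_2]$. Hence $\sigma\log N(t_1)\to M$, and eventually $\Pi\le e^{(M-d)/\sigma}$ on the support of $\chi'$. By \eqref{l2}, $W$ is bounded in $L^1(I_T)$. Gronwall's inequality yields
\[
N(t_2)\ge N(t_1)\exp\Big(-\frac1\sigma\|R^\gamma\|_{L^1(0,T;L^\infty)}\Big)-Ce^{(M-d)/\sigma}=e^{(M+o(1))/\sigma}.
\]
As $\limsup\sigma\log N(t_2)\le\max_{[a,b]}h(\cdot,t_2)$, we obtain \eqref{persist}. The symmetry $(u,R)\mapsto(-u,-R)$ gives the analogous statement for minima.

\emph{Step 2: the variation of $h$ does not decrease.} For $n\in\mathbb N$ let
\[
V_n(t)=\max\Big\{\sum_{j=1}^{2n}(-1)^jh(x_j,t)\;:\;x_1\le x_2\le\dots\le x_{2n}\le x_1+1\Big\}.
\]
This is the largest integral of $u(t)$ over a union of at most $n$ arcs of the circle $\R/\mathbb Z$. The function $V_n$ is continuous, and $\sup_nV_n(t)=\int_Iu_+(t)\,dx$. We claim that each $t_1<T$ has a right neighborhood on which $V_n\ge V_n(t_1)$.

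At all times $V_n\ge\max(0,\int_Iu_0)$. So we may assume that this inequality is strict at $t_1$. Take a maximizer at time $t_1$ with the least possible number $k$ of arcs. Denote its endpoints by $x_1,\dots,x_{2k}$, and put $x_{2k+1}=x_1+1$. The integral of $u(t_1)$ is positive over each arc and negative over each gap, since otherwise we could delete an arc or fill a gap. Thus the values $h(x_j,t_1)$ rise and fall strictly in alternation.

For $j=1,\dots,2k$ choose $y_j\in(x_j,x_{j+1})$ such that $h(y_j,t_1)$ lies strictly between $h(x_j,t_1)$ and $h(x_{j+1},t_1)$, and put $y_0=y_{2k}-1$. If $t_2>t_1$ is close to $t_1$, Step 1 applies to $(-1)^jh$ on $[y_{j-1},y_j]$ for every $j$. It provides points $x_j'\in[y_{j-1},y_j]$ with $(-1)^jh(x_j',t_2)\ge(-1)^jh(x_j,t_1)$. These points are ordered, and $x'_{2k}\le x_1'+1$. Hence $V_n(t_2)\ge V_n(t_1)$, as claimed.

By continuity, $V_n$ is nondecreasing. Therefore $\int_Iu_+(t)\ge\int_I(u_0)_+$. Since $|u|=2u_+-u$ and the mean of $u$ is conserved, the lemma follows.
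\end{proof}

\begin{proposition}[Convergence of approximate solutions]\label{prop:conv}
Let Assumption $\mathcal A$ hold. Suppose that $\eps^2=o(\gamma)$, or that $u_0$ has one sign. Then the whole sequence $u^\gamma$ converges to $\bar u$ in $C([0,T];L^m(I))$ for all $m\in[1,4)$, and $\bar u$ is a weak solution of \eqref{cl}.
\end{proposition}

\begin{proof}
From any subsequence we extract one for which \eqref{hconv} and Lemma \ref{lem:modulus} hold. Weak lower semicontinuity gives $|u|\le r$. For almost every $t$ we have
\[
\|u_0\|_1\le\|u(t)\|_1\le\|r(t)\|_1\le\|u_0\|_1 .
\]
The first inequality is Lemma \ref{lem:l1}, or conservation of the mean if $u_0$ has one sign. The last one is \eqref{entineq} with $\kappa=0$ and $\varphi=\varphi(t)$. Hence $|u|=r$. So the $L^2(I_T)$-norms of $u^\gamma$ converge to the norm of the weak limit. It follows that $u^\gamma\to u$ in $L^m(I_T)$ for $m<4$, and that $u$ is a weak solution of \eqref{cl}.

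For $\kappa=0$, the left side of \eqref{entineq} is a nonnegative functional of $\varphi$. It vanishes when $\varphi$ depends only on $t$, because $\|r(t)\|_1=\|u_0\|_1$. Every test function is dominated in modulus by one of this type, so the functional is zero. Thus $r$ is a weak solution with datum $|u_0|$. Proposition \ref{prop:char} gives $u=\bar u$.

It remains to prove uniformity in time. We may assume that $u^\gamma(t')\to\bar u(t')$ in $L^2(I)$ for $t'=0$ and for almost every $t'$. Let $t_\gamma\to t$ along any subsequence, so that $u^\gamma(t_\gamma)\rightharpoonup\bar u(t)$. By \eqref{l2},
\[
\limsup\|u^\gamma(t_\gamma)\|_2\le\|\bar u(t')\|_2=\|\bar r(t')\|_2
\]
for $t'=0$ and for almost every $t'<t$. If $t>0$, we let $t'\uparrow t$ and use the continuity of $\bar r$. In both cases $u^\gamma(t_\gamma)\to\bar u(t)$ strongly in $L^2(I)$. This is equivalent to convergence in $C([0,T];L^2)$. Interpolation gives the other exponents. The limit does not depend on the subsequence, so the whole sequence converges.
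\end{proof}

\subsection{Asymptotics for the diffusive-dispersive equation \eqref{main}}
We consider smooth periodic initial data $u_0^\gamma$ with
\begin{equation}\label{data}
\|u_0^\gamma-u_0\|_2\to0,\qquad\|u_0^\gamma\|_4^4+\gamma\|u^\gamma_{0,x}\|_2^2\le C .
\end{equation}
Such data exist for every $u_0\in L^4(I)$, by mollification at scale $\sqrt\gamma$. For smooth $u_0$ one can take $u_0^\gamma=u_0$. Smooth solutions of \eqref{main} satisfy
\begin{equation}\label{energy}
\frac d{dt}\int_I\Big(\frac{u^4}4+\frac\gamma2u_x^2\Big)dx=-\eps\int_I\big(3u^2u_x^2+\gamma u_{xx}^2\big)dx .
\end{equation}
For $\eps>0$, the contraction argument for semilinear parabolic equations in $H^1$ and \eqref{energy} provide a unique global smooth solution $u^\gamma$ with datum $u_0^\gamma$. For $\eps=0$ the same is classical, see \cite{Bou}.

\begin{theorem}[Main result I]\label{thm1}
Let $u_0\in L^4(I)$, and let $u^\gamma$ solve \eqref{main} with data satisfying \eqref{data}. Suppose that
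\[
\eps^2/\gamma\to0\qquad\text{and}\qquad\gamma/\eps\to0 .
\]
Then, for every $T>0$ and $m\in[1,4)$,
\[
\sup_{0\le t\le T}\|u^\gamma(t)-\bar u(t)\|_m\to0,
\]
where $\bar u$ is the weak solution of \eqref{cl} given by \eqref{formula}. In particular $|u^\gamma|$ converges to the entropy solution with datum $|u_0|$.\\
If $u_0$ has one sign, the condition $\eps^2/\gamma\to0$ can be dropped, and the limit is the entropy solution of \eqref{cl}.
\end{theorem}

\begin{proof}
By \eqref{data} and \eqref{energy}, Assumption $\mathcal A$ holds with $R^\gamma=0$. Apply Proposition \ref{prop:conv}.
\end{proof}

The upper bound on the dispersion cannot be relaxed.

\begin{theorem}[Main result II]\label{thm2}
Let $u^\gamma$ solve \eqref{main} with data satisfying \eqref{data}, where $\gamma\to0$ and $0\le\eps\le C\gamma$. If $\|\bar r(T)\|_2<\|u_0\|_2$, then no subsequence of $u^\gamma$ converges in $L^1(I_T)$. Unless $|u_0|$ is constant, this is the case for all large $T$.
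\end{theorem}

\begin{proof}
Suppose that $u^\gamma\to u$ in $L^1(I_T)$ along a subsequence, and put $r=|u|$. By \eqref{energy}, $u^\gamma$ is bounded in $L^\infty(0,T;L^4)$. Fix $\kappa>0$. We integrate \eqref{ric2} in time, with $\tilde u$ a smooth approximation of $u$. This shows that $u^\gamma-s\to0$ in $L^1(I_T)$, and by \eqref{ric1} also in $L^3(I_T)$. Consequently
\[
\gamma\iint_{I_T}cz_x^2=2\iint_{I_T}c\,(u^\gamma-s)^2\to0 .
\]
Since $\eps\le C\gamma$, \eqref{bounds} shows that $\mu$ and $\eps\sigma Y_2$ tend to zero in $L^1(I_T)$. Moreover
\[
B=\gamma c_{xx}-\frac32\gamma cz_x^2+\eps c_x-\eps\sigma Y_2
\]
tends to zero when integrated against smooth periodic functions. Passing to the limit in \eqref{balance}, we obtain \eqref{entineq} with equality for every $\kappa>0$, and then for $\kappa=0$.

By Proposition \ref{prop:char}(i), $r=\bar r$. Therefore $\int_I\eta_\kappa(\bar r(T))\,dx=\int_I\eta_\kappa(u_0)\,dx$ for all $\kappa$. As $2\kappa(\eta_\kappa(a)-\kappa)\uparrow a^2$ for $\kappa\to\infty$, we get $\|\bar r(T)\|_2=\|u_0\|_2$, a contradiction.

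Finally, by \eqref{tv}, $\bar r(t)$ tends uniformly to its mean $\|u_0\|_1$ as $t\to\infty$. This number is smaller than $\|u_0\|_2$ unless $|u_0|$ is constant.
\end{proof}

\begin{remark}
Theorems \ref{thm1} and \ref{thm2} carry over to the Gardner flux $u^3+au^2+bu$. The unknown $u+a/3$ solves \eqref{main} in the frame that moves with speed $b-a^2/3$.
\end{remark}

\subsection{Asymptotics for the hyperbolic-parabolic approximation}
For the cubic flux and relaxation parameters $\alpha,\beta>0$, the system proposed in \cite{BDR} reads
\begin{equation}\label{bdr}
\begin{aligned}
u_t+(u^3+\psi)_x&=\eps u_{xx},\\
\alpha^{-1}\psi_t+(u^3+\psi)_x&=-w+\eps\alpha^{-1}\psi_{xx},\\
\beta w_t-\gamma p_x&=\psi,\\
p_t-w_x&=\eps p_{xx}.
\end{aligned}
\end{equation}
We prescribe smooth periodic data such that $u(\cdot,0)=u_0^\gamma$ satisfies \eqref{data} and
\begin{equation}\label{bdrdata}
p(\cdot,0)=u^\gamma_{0,x},\qquad\alpha^{-1}\|\psi(\cdot,0)\|_2^2+\beta\|w(\cdot,0)\|_2^2\le C .
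\end{equation}
For fixed smooth $u_0$ this includes the prepared data of \cite{BDR}. The entropy found there is
\[
E(t)=\int_I\Big(\frac{u^4}4+\frac\gamma2p^2+\frac{\psi^2}{2\alpha}+\frac\beta2w^2\Big)dx .
\]
By a \emph{finite-energy solution} we mean a distributional solution, weakly continuous in time, with
\begin{equation}\label{bdrenergy}
E(t)+\eps\int_0^t\!\!\int_I\Big(\frac34\big((u|u|)_x\big)^2+\gamma p_x^2+\frac{\psi_x^2}\alpha\Big)dx\,dt'\le E(0)\qquad(0\le t\le T).
\end{equation}
Smooth solutions satisfy \eqref{bdrenergy} with equality, as one sees by testing \eqref{bdr} with $(u^3,\psi,w,\gamma p)$. The quantity $p-u_x+\alpha^{-1}\psi_x$ solves the heat equation. Hence
\begin{equation}\label{constraint}
p=(u-\xi)_x,\qquad\xi=\alpha^{-1}\big(\psi-e^{\eps t\partial_x^2}\psi(\cdot,0)\big).
\end{equation}
Finite-energy solutions exist for all positive values of the parameters. Indeed, the Fourier--Galerkin approximations satisfy \eqref{bdrenergy} and \eqref{constraint}. So their first component is bounded in $L^\infty(0,T;L^4)\cap L^2(0,T;H^1)$. By the Aubin--Lions lemma it is precompact in $L^3(I_T)$, which suffices to pass to the limit.

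\begin{theorem}[Main result III]\label{thm3}
Let $(u^\gamma,\psi^\gamma,w^\gamma,p^\gamma)$ be any finite-energy solutions of \eqref{bdr} with data satisfying \eqref{data} and \eqref{bdrdata}. Suppose that
\[
\eps^2/\gamma\to0,\qquad\gamma/\eps\to0,\qquad\alpha^{-1}+\beta\le C\eps^{12}.
\]
Then $\sup_{0\le t\le T}\|u^\gamma(t)-\bar u(t)\|_m\to0$ for every $m\in[1,4)$.
\end{theorem}

\begin{proof}
We omit the superscript $\gamma$. Put $\ell=\eps^2$, and let $J$ be the convolution in $x$ with a standard mollifier supported in $[-\ell,\ell]$. We show that
\[
U=Ju+b,\qquad b=\beta Jw_x,
\]
satisfies Assumption $\mathcal A$. The first and third equations of \eqref{bdr} give
\[
U_t=-J(u^3)_x+\eps Ju_{xx}+\gamma Jp_{xx}.
\]
By \eqref{constraint}, $U$ is therefore a regular solution of \eqref{forced} with $R=R_1+R_2$, where
\[
R_1=U^3-(Ju)^3-\eps b_x-\gamma b_{xx}-\gamma J\xi_{xx},\qquad R_2=(Ju)^3-J(u^3).
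\]

By \eqref{bdrenergy} we have $\|u\|_4\le C$ and $\|\beta w\|_2+\|\xi\|_2\le C\ell^3$, uniformly in time. Hence
\[
\|\partial_x^jb\|_2+\ell^{1/2}\|\partial_x^jb\|_\infty\le C\ell^{2-j}\quad(j=0,1,2),\qquad\|J\xi_{xx}\|_2+\ell^{1/2}\|J\xi_{xx}\|_\infty\le C\ell,
\]
and $\|Ju\|_\infty\le C\ell^{-1/4}$. In particular $U$ is bounded in $L^\infty(0,T;L^4)$, and
\[
\|R_1\|_2\le C(\eps^3+\gamma)=o(\sqrt\gamma),\qquad\|R_1\|_\infty\le C(\eps^2+\gamma/\eps)\to0 .
\]

To estimate $R_2$, fix $(x,t)$. Let $A$ be the maximum of $|u|$ and $\delta\le2A$ the oscillation of $u$ on $[x-\ell,x+\ell]$. Put $\omega=\int_{x-\ell}^{x+\ell}|(u|u|)_x|\,dx'$. Then $A\delta\le2\omega$. Taylor expansion of $u^3$ about $Ju(x,t)$ gives
\[
|R_2|\le3A\delta^2\le C\omega^{3/2}.
\]
We also have $|R_2|\le2J|u|^3\le C\ell^{-3/4}$. Thus $R_2^2=|R_2|^{4/3}|R_2|^{2/3}\le C\ell^{-1/2}\omega^2$. With $X(t)=\|(u|u|)_x\|_2$ one has $\|\omega\|_2\le2\ell X$ and $\|\omega\|_\infty\le\sqrt{2\ell}\,X$. Since $\int_0^TX^2\,dt\le C/\eps$ by \eqref{bdrenergy}, it follows that
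\[
\|R_2\|_{L^2(I_T)}^2\le C\ell^{3/2}/\eps=C\eps^2=o(\gamma),\qquad\|R_2\|_{L^1(0,T;L^\infty)}\le C(\ell/\eps)^{3/4}\to0 .
\]

Finally, \eqref{constraint} and $\|p\|_2\le C/\sqrt\gamma$ give, uniformly in time,
\[
\|u-U\|_2\le\ell\|p\|_2+2\|\xi\|_2+\|b\|_2\le C\big(\eps^2/\sqrt\gamma+\eps^4\big)\to0 .
\]
So Assumption $\mathcal A$ holds for $U$. Proposition \ref{prop:conv}, the last estimate and interpolation complete the proof.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Undercompressive shock wave}
Let $u_0$ be piecewise constant, with a jump from $u_l>0$ to $u_r<0$ at $x=0$. Near the origin and for small times, $\bar r$ is the classical shock or rarefaction wave from $u_l$ to $|u_r|$. All speeds in this wave exceed $u_l^2$. The sign of $\bar u$ changes along the level curve $\{H=0\}$, which is therefore the line $x=u_l^2t$. So $\bar u$ consists of an undercompressive shock from $u_l$ to $-u_l$ with speed $u_l^2$, followed by a classical wave from $-u_l$ to $u_r$. This is the pattern predicted by the traveling wave analysis of \cite{JMS} when $\theta\to0$ in \eqref{kinetic}. Theorems \ref{thm1} and \ref{thm3} prove that it is selected, and \eqref{formula} continues it through all later interactions.

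\subsection{Smooth periodic datum}
Let $u_0(x)=\sin2\pi x$. The Kruzhkov solution tends to zero for large times. In contrast, $\|\bar u(t)\|_1=2/\pi$ for all $t$, and \eqref{tv} shows that $|\bar u(t)|\to2/\pi$ uniformly. Since $G'$ changes sign twice per period, $\bar u$ approaches a square wave of amplitude $2/\pi$. Thus the limit is nonclassical even for this analytic datum.

\section{Conclusions and future outlook}\label{sec:conclusions}
For the cubic flux with $\gamma>0$, the boundary between strong convergence and persistent oscillations lies at $\gamma\sim\eps$, and not at $\gamma\sim\eps^2$. Between these two scales the limit does not depend on how $\gamma$ and $\eps$ are related. It is given by \eqref{formula} and is also attained by the relaxation system \eqref{bdr}.

Lemmas \ref{lem:entropy} and \ref{lem:exp} use the cubic flux and the sign of $\gamma$ in an essential way. Other fluxes and the case $\gamma<0$ are not covered. We have not identified the limit for sign-changing data when $\gamma\sim\eps^2$, nor the weak limit when $\gamma\sim\eps$. The compactness argument gives no rate, and the exponent $12$ in Theorem \ref{thm3} has not been optimized. For computations it would be useful to know how slowly $\alpha$ may grow.

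\end{document}
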